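\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\bF{\mathbb{F}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\eps{\varepsilon}
\def\Tr{\mathrm{Tr}}
\def\tr{\mathrm{tr}}
\def\Re{\mathrm{Re}\,}
\def\hs{\mathrm{hs}}
\def\map{\mathrm{map}}
\def\tH{\widetilde H}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Free and Random Matrix Transportation]
{Free transportation, random matrix transportation and spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct non-commutative polynomials whose maximum against GUE matrices is
asymptotically the ground state energy of the spherical $p$-spin glass, while
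their supremum against a semicircular system in the free group factor is the
strictly smaller threshold energy. We deduce that, for polynomial multi-matrix
models, the free Wasserstein distance, the large $N$ classical Wasserstein
distance and the least cost of a free transport map can differ by arbitrarily
large factors.
\end{abstract}

\section*{Introduction}

The quadratic cost of transporting a Gaussian measure on $\bR^D$ to another
measure can be computed either with couplings or with maps, since the optimal
coupling is the graph of a map by Brenier's theorem \cite{Br}. Talagrand's
transportation cost inequality (TCI) \cite{T} bounds this cost in terms of
relative entropy.

Ph.~Biane and D.~Voiculescu \cite{BV} introduced the free Wasserstein distance
$W_2$. F.~Hiai and Y.~Ueda \cite{HU} proved the free TCI for multi-variables by
applying the classical one to $N\times N$ matrices and letting $N\to\infty$.
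The bridge they used is
\begin{equation}\label{F-0.1}
W_2\le\liminf_{N\to\infty}W_{2,N},
\end{equation}
where $W_{2,N}$ is the normalized classical distance between two random matrix
models and $W_2$ is the free distance between their limits. They also asked for
a non-commutative form of the Hamilton--Jacobi approach of M.~Ledoux \cite{L}.
Both the transportation cost and the Hopf--Lax formula are optimization problems
over matrices, so a common question lies behind them. Can the large $N$ limit of
such a problem be found by solving it with a semicircular system in place of the
GUE matrices?

The free problem can be posed in two ways. One may let the unknown range over
all tracial von Neumann algebras containing the semicircular system, as in the
definition of $W_2$. This can overshoot: \eqref{F-0.1} is strict for certain
models \cite[\S6.1]{GJNS}, \cite[\S4.4]{J1}, and its sharpness for natural
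models is listed as a problem in \cite[\S1.1]{J2}. Alternatively, one may look
for the unknown in the free group factor generated by the semicircular system,
with extra free noise if desired. Free transport maps and strong solutions of
free stochastic differential equations live there, and near quadratic potentials
this choice is the right one \cite{GuS,JLS}. Since GUE matrices are generic, one
might expect it to be right always.

We show that it is not, and we compute what each side sees. For every $p\ge3$ we
give explicit polynomials for which, up to an arbitrarily small error,
$$
\text{maximum over matrices}=E_0(p),\qquad
\text{supremum over the free group factor}=E_\infty(p).
$$
Here $E_0(p)$ is the ground state energy of the spherical $p$-spin glass and
$E_\infty(p)=2\sqrt{(p-1)/p}$ is its threshold energy. One has
$E_0(p)>E_\infty(p)$, and the ratio tends to infinity with $p$. In particular,
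the embedding of a free group factor into a matrix ultraproduct given by
sufficiently many GUE matrices is not existential.

For transportation we obtain multi-matrix models with polynomial potentials for
which
$$
W_2\ \ll\ W_{2,N}\ \ll\ \text{the cost of every free transport map}
$$
with arbitrarily large ratios. The limit laws are as tame as possible, being
images of a semicircular system under polynomial automorphisms. Nevertheless the
classical Brenier maps to these models can fail to have any non-commutative
limit. We do not prove that $W_{2,N}$ converges, and our examples use a large
number of variables.

The phenomenon is the matrix counterpart of the theorem of D.~Gamarnik and
M.~Sudan \cite{GaS} that local algorithms on random regular graphs are not
optimal. Our upper bound in the free group factor adapts the branching overlap
gap argument of B.~Huang and M.~Sellke \cite{HS1,HS2}, which uses the uniform
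concentration of E.~Subag \cite{Su3}. The matching lower bound is a free version
of Subag's Hessian algorithm \cite{Su2}. We also use the expansion property of
random matrices \cite{Ha,Pi} and the quiet planting method \cite{AC,PWB}. What is
new here is the realization of the spin glass by a fixed polynomial in GUE
matrices, the evaluation of that polynomial in the free group factor, and the
consequences for transportation. Matrix ultraproducts and free group factors
were already known to differ in their first-order theories (see \cite{Pe} and
\cite[Remark 1.2]{J2}), and the two free entropies were recently separated
\cite{O,J3}. These results are related in spirit but are not used.

After preliminaries in \S1, we evaluate the maximum over matrices in \S2 (see
Theorem \ref{T-2.1}) and the supremum over the free group factor in \S3 (see
Theorem \ref{T-3.1}). The three transportation costs are separated in \S4 (see
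Theorem \ref{T-4.1}).

\section{Preliminaries}

\subsection{Notations}
We write $\tr=\frac1N\Tr$ on $N\times N$ matrices. For tuples of self-adjoint
elements in a tracial $W^*$-probability space, put
$\<x,y\>:=\sum_i\tau(x_iy_i)$ and $\|x\|_2:=\<x,x\>^{1/2}$. The operator norm is
$\|\cdot\|$. Thus the self-adjoint matrices form a Euclidean space $M_N^{sa}$ of
dimension $D:=N^2$, and we let $M_{N,R}^{sa}$ be its operator norm ball of radius
$R$. We put $\cF:=L(\bF_\infty)$ and denote the standard semicircle law by
$\gamma_{0,2}$.

A GUE matrix $G$ is a centered Gaussian vector in $M_N^{sa}$ with covariance
$I/D$, and a GUE tuple has independent GUE entries. Such a tuple converges almost
surely in moments to a standard semicircular system \cite{Vo}. Moreover
$\|G\|\to2$, the moments of $\|G\|$ are bounded in $N$, and $\|G\|\le3$ outside
an event of probability $e^{-cN}$. ``With high probability'' means with
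probability tending to one as $N\to\infty$, all other parameters being fixed.

\begin{lemma}\label{L-1.1}
Let $s$ be a countable standard semicircular system and let
$x_1,\dots,x_k\in W^*(s)$ be self-adjoint with norm at most $R$. Given a GUE
family $G$ with the same index set, there are random
$X_1,\dots,X_k\in M_{N,R}^{sa}$ such that the moments of $(G,X)$ converge in
probability to those of $(s,x)$.
\end{lemma}

\begin{proof}
Let $r_R$ be the retraction of $\bR$ onto $[-R,R]$, which acts as a contraction
for $\|\cdot\|_2$. If the self-adjoint polynomials $P_i(s)$ are close to $x_i$ in
$\|\cdot\|_2$, then so are $r_R(P_i(s))$. By polynomial approximation of $r_R$,
the moments of $(G,r_R(P(G)))$ converge to those of $(s,r_R(P(s)))$. A diagonal
argument finishes the proof.
\end{proof}

\subsection{Three transportation costs}
Let $Q=\sum_{i=1}^nX_i^2/2a_i^2$ with $a_i>0$. For a self-adjoint polynomial $V$,
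let $\lambda_N(V)$ be the probability measure on $(M_N^{sa})^n$ with density
proportional to $\exp(-N\Tr\,V)$. The limit $\tau_Q$ of $\lambda_N(Q)$ is the law
of a semicircular system $S$ with variances $a_i^2$. It is one of the reference
distributions in \cite{HU}.

We call $V$ \emph{triangular} over $Q$ if $V=Q\circ\Theta^{-1}$, where
$\Theta(x,y)=(x,y+h(x))$ for some splitting of the variables and some tuple $h$
of self-adjoint polynomials. Since $\Theta$ preserves Lebesgue measure,
$\lambda_N(V)$ is the image of $\lambda_N(Q)$ under $\Theta$. Hence it converges
to the law $\tau_V$ of $\Theta(S)$, and $C^*(\Theta(S))=C^*(S)$. We consider the
following costs.
\begin{itemize}
\item $W_2$ is the infimum of $\|X-S\|_2$ over tuples with laws $\tau_V$ and
$\tau_Q$ in an arbitrary tracial $W^*$-probability space.
\item $W_{2,N}$ is the classical Wasserstein distance between $\lambda_N(V)$ and
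$\lambda_N(Q)$ for the norm $\|\cdot\|_2$.
\item $W_2^\map$ is the infimum of $\|X-S\|_2$ over tuples $X$ in $W^*(S)*\cF$
with law $\tau_V$. Allowing the free noise $\cF$ can only lower this infimum.
\end{itemize}
Inequality \eqref{F-0.1} follows from \cite[Lemma 1.3]{HU} and the lower
semi-continuity of $W_2$.

\subsection{Gaussian processes}
All Gaussian processes below are centered. See \cite[Chapters 1, 2]{AT} for
$1^\circ$--$3^\circ$.
\begin{itemize}
\item[$1^\circ$] A $\sigma$-Lipschitz function of a standard Gaussian vector is
sub-Gaussian about its mean with variance $\sigma^2$. This applies to the
supremum of a process whose variances are at most $\sigma^2$.
\item[$2^\circ$] (Sudakov--Fernique.) If $\bE(Y_s-Y_t)^2\le\bE(Y'_s-Y'_t)^2$ for
all $s,t$, then $\bE\sup Y\le\bE\sup Y'$. If instead the index set $\cT$ is
finite and these two quantities always differ by at most $\kappa$, then
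$|\bE\max Y-\bE\max Y'|\le\sqrt{\kappa\log|\cT|}$ \cite{Ch}.
\item[$3^\circ$] (Dudley.) If $Y$ is indexed by a subset of the ball of radius
$R$ in $\bR^D$ and $\bE(Y_s-Y_t)^2\le C^2\|s-t\|_2^2/D$, then
$\bE\sup_{\|s-t\|_2\le\eta}|Y_s-Y_t|$ is at most a universal multiple of
$C\int_0^\eta\sqrt{\log(3R/r)}\,dr$ for $\eta\le R$.
\item[$4^\circ$] (\cite[Theorem 2.7]{BBvH}.) Let $A=\sum\gamma_iA_i$ with real
symmetric $D\times D$ matrices $A_i$ and independent standard Gaussians
$\gamma_i$. Let $A_{\rm free}=\sum A_i\otimes s_i$ with free standard
semicirculars $s_i$. Put $\sigma^2=\|\bE A^2\|$, and let $\nu^2$ be the norm of
the covariance matrix of the entries of $A$. Then the $2k$th roots of the
normalized $2k$th moments of $A$ (in expectation) and of $A_{\rm free}$ differ by
at most $2k^{3/4}\sqrt{\sigma\nu}$.
\end{itemize}

\subsection{The spherical spin glass}
Fix $p\ge3$ and put $\xi(q):=q^p$. For a standard Gaussian tensor $J$, let
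$$
\tH(x):=D^{-1/2}\<J,x^{\otimes p}\>,\qquad x\in\bR^D,
$$
so that $\bE\tH(x)\tH(y)=\xi(\<x,y\>)/D$. The limit
$E_0(p):=\lim_D\bE\max_{\|x\|_2=1}\tH(x)$ exists and is strictly larger than
$$
E_\infty(p):=\int_0^1\sqrt{\xi''(q)}\,dq=2\sqrt{(p-1)/p};
$$
see \cite{ABC,Su1}. For example, $E_0(3)\approx1.657$ and
$E_\infty(3)\approx1.633$. As $p\to\infty$ one has $E_0(p)\sim\sqrt{\log p}$
\cite{PWB}.

Let $\Lambda$ be the maximum of $D^{-1/2}\<J,y_1\otimes\dots\otimes y_p\>$ over
unit vectors $y_i$. Since
$\|\bigotimes y_i-\bigotimes y_i'\|_2^2\le\sum\|y_i-y_i'\|_2^2$, we have
$\bE\Lambda\le p$ by $2^\circ$. The function $\tH$ is
$pr^{p-1}\Lambda$-Lipschitz on the ball of radius $r$.

\section{The maximum over matrices}

Let $u=(u_1,\dots,u_K)$ and $z$ be self-adjoint variables. For
$j\in\{1,\dots,K\}^{p-1}$ put
$$
w_j(u,z):=K^{-(p-1)/2}\,z\,u_{j_1}z\,u_{j_2}z\cdots u_{j_{p-1}}z .
$$
Let $f(u,z)$ be the list of the real and imaginary parts of all the $w_j$. It has
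$d:=2K^{p-1}$ self-adjoint entries, and
$\<f,f'\>=\Re\sum_j\tau(w_j^*w_j')$. For a $d$-tuple $g$ we define
$$
H(u,g,z):=\<g,f(u,z)\>.
$$
This is the trace of a polynomial which does not depend on $N$.

\begin{thm}\label{T-2.1}
Let $p\ge3$, $R\ge3$ and $\eps>0$. For all sufficiently large $K$, a GUE tuple
$(U,G)$ almost surely satisfies
$$
\limsup_{N\to\infty}\Bigl|\max\bigl\{H(U,G,Z):Z\in M_{N,R}^{sa},\
\|Z\|_2\le1\bigr\}-E_0(p)\Bigr|\le\eps .
$$
\end{thm}

The letters $U_j$ serve to separate the $p$ copies of $Z$, so that $f(U,Z)$ has
nearly the same inner products as $Z^{\otimes p}$. Put
$\Phi(A):=\frac1K\sum_jU_jAU_j$. We call $U$ \emph{good} if $\|U_j\|\le3$ for all
$j$, the Gram matrix $(\tr\,U_iU_j)$ has norm at most $2$, and
\begin{equation}\label{F-2.1}
|\tr(B\Phi(A))-\tr A\,\tr B|\le c_0K^{-1/2}\|A\|\,\|B\|
\end{equation}
for all matrices $A,B$. Here $c_0$ is the universal constant in the next lemma.

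\begin{lemma}\label{L-2.2}
There is $c_0$ such that, for $K\ge c_0^2$, a GUE $K$-tuple is good outside an
event whose probability is exponentially small in $N$. For good $U$ and
$Z,Z'\in M_{N,R}^{sa}$ we have
\begin{gather}
\bigl|\<f(U,Z),f(U,Z')\>-\<Z,Z'\>^p\bigr|\le CK^{-1/2},\label{F-2.2}\\
\|f(U,Z)-f(U,Z')\|_2\le C\|Z-Z'\|_2,\label{F-2.3}
\end{gather}
where $C$ depends only on $p$ and $R$.
\end{lemma}

\begin{proof}
The first two requirements for goodness are standard. For fixed contractions
$A,B$, the quantity $\tr(B\Phi(A))$ is a quadratic form in $KD$ standard
Gaussians, with mean $\tr A\,\tr B$ and with matrix of norm at most $1/KD$. By
the Hanson--Wright inequality \cite[Theorem 6.2.1]{Ve}, a deviation larger than
$\lambda\le1$ has probability at most $4e^{-cKD\lambda^2}$. The operator norm
unit ball has a $\frac14$-net of size $9^{2D}$, and the norm of a bilinear form
is at most twice its maximum on this net. A union bound gives \eqref{F-2.1}.

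Put $A_1=ZZ'$ and $A_{k+1}=Z\Phi(A_k)Z'$. Then
$\sum_jw_j(U,Z)^*w_j(U,Z')=A_p$ and $\|A_k\|\le(9R^2)^k$. By \eqref{F-2.1} with
$B=Z'Z$,
$$
|\tr A_{k+1}-\<Z,Z'\>\,\tr A_k|\le c_0K^{-1/2}R^2\|A_k\|,
$$
and \eqref{F-2.2} follows by induction. For \eqref{F-2.3}, telescoping gives
$$
\|w_j(U,Z)-w_j(U,Z')\|_2\le K^{-(p-1)/2}p(3R)^{p-1}\|Z-Z'\|_2 ,
$$
and we sum the squares over $j$.
\end{proof}

From now on $\tH$ is defined on $M_N^{sa}\cong\bR^D$.

\begin{lemma}\label{L-2.3}
Given $p,R,k$ and $\eps>0$, the following holds for all sufficiently large $K$.
Let $U$ be good, let $\cT\subset(M_{N,R}^{sa})^k$ be non-empty, and let $c_{li}$
be finitely many real numbers with $\sum|c_{li}|\le3$. If $G^l$ are independent
GUE $d$-tuples and $\tH_l$ are independent copies of $\tH$, then
$$
\Bigl|\bE\sup_{Z\in\cT}\sum_{l,i}c_{li}H(U,G^l,Z_i)
-\bE\sup_{Z\in\cT}\sum_{l,i}c_{li}\tH_l(Z_i)\Bigr|\le\eps .
$$
\end{lemma}

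\begin{proof}
The process $H(U,G,\cdot)$ has covariance $\<f(U,Z),f(U,Z')\>/D$. By
\eqref{F-2.3} and $3^\circ$, there is $\eta=\eta(p,R,\eps)$ such that replacing
$\cT$ by an $\eta$-net inside $\cT$ changes each expectation by at most $\eps/3$.
The net can be taken of size at most $(3R/\eta)^{kD}$. By \eqref{F-2.2}, the
covariances of the two processes differ by at most $9CK^{-1/2}/D$. By $2^\circ$,
the expected maxima on the net differ by at most
$(36CK^{-1/2}k\log(3R/\eta))^{1/2}$, which is less than $\eps/3$ for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2.1}]
Let $\cT=\{Z\in M_{N,R}^{sa}:\|Z\|_2\le1\}$. By rotation invariance, a maximizer
of $\tH$ on the unit sphere can be chosen uniformly distributed. A uniform unit
vector is a normalized GUE matrix, so it lies in $\cT$ with high probability.
Together with homogeneity and $1^\circ$, this gives
$\bE\sup_\cT\tH\to E_0(p)$. Now condition on a good $U$, and apply Lemma
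\ref{L-2.3}, $1^\circ$ and the Borel--Cantelli lemma.
\end{proof}

\section{The supremum over the free group factor}

Let $(u,g)$ be a standard semicircular system of $K+d$ elements. Put
$$
E_{\rm free}(p,K,R):=\sup\bigl\{H(u,g,z):z=z^*\in W^*(u,g)*\cF,\
\|z\|\le R,\ \|z\|_2\le1\bigr\}.
$$
The supremum over $W^*(u,g)$ alone is the same, because $W^*(u,g)*\cF$ embeds
over $W^*(u,g)$ into its ultrapower \cite{Po}.

\begin{thm}\label{T-3.1}
For every $p\ge3$ and $R\ge3$,
$$
\limsup_{K\to\infty}E_{\rm free}(p,K,R)\le E_\infty(p),
\qquad\text{and}\qquad
\lim_{R\to\infty}\liminf_{K\to\infty}E_{\rm free}(p,K,R)=E_\infty(p).
$$
\end{thm}

An inclusion $\cN\subset\cM$ is called \emph{existential} if, for finite
self-adjoint tuples $a$ in $\cN$ and $b$ in $\cM$, the moments of $(a,b)$ can be
approximated by those of $(a,b')$ with $b'$ in $\cN$ and $\|b_i'\|\le\|b_i\|$.
Theorems \ref{T-2.1} and \ref{T-3.1} with $p=3$ immediately give the following.

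\begin{cor}\label{C-3.2}
For all sufficiently large $n$, almost every sequence of GUE $n$-tuples defines,
for every free ultrafilter $\omega$, an embedding
$L(\bF_n)\subset\prod_\omega M_N(\mathbb{C})$ which is not existential.
\end{cor}

\subsection{The upper bound}
Every element of the free group factor is built continuously from the noise. At
each instant it therefore has many mutually orthogonal continuations, all of
which gain the same energy. The next lemma, which follows \cite{HS2}, bounds the
gain that so many continuations can achieve simultaneously.

\begin{lemma}\label{L-3.3}
Let $0\le t\le t'\le1$, $0\le q\le q'\le1$ and $D>m\ge1$. Let $\cT$ consist of
all $(x,x_1,\dots,x_m)$ in $(\bR^D)^{m+1}$ such that $\|x\|_2^2=q$ and the
vectors $v_i:=x_i-x$ are orthogonal to $x$ and to each other, with
$\|v_i\|_2^2=q'-q$. Put
\begin{equation}\label{F-3.1}
\widetilde Y:=\frac1m\sum_{i=1}^m\Bigl\{\sqrt t\,\bigl(\tH_0(x_i)-\tH_0(x)\bigr)
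+\sqrt{t'-t}\,\tH_i(x_i)\Bigr\}.
\end{equation}
Then
$$
\bE\sup_\cT\widetilde Y\le\sqrt{(q'-q)\bigl(t'\xi'(q')-t\xi'(q)\bigr)}+\kappa_m,
\qquad\kappa_m:=\sqrt{\frac{2\log3m}{m}}+\frac{4p^2}{\sqrt m}.
$$
\end{lemma}

\begin{proof}
Let $\Psi(x)$ be the supremum with $x$ fixed. Its law does not depend on $x$. The
$m$ summands in \eqref{F-3.1} are uncorrelated, since
$\<x_i,x_j\>=\<x_i,x\>=q$ for $i\ne j$. Each has variance at most $1/D$, so
$\Psi(x)$ is sub-Gaussian about its mean with variance $1/mD$.

The unit sphere has a $\frac1m$-net of size $(3m)^D$. Any $x$ is carried to
$\sqrt q$ times a point of the net by a rotation within $1/m$ of the identity,
and rotations preserve $\cT$. Using the Lipschitz bound in \S\S1.4, we get for
any fixed $x$
$$
\bE\sup_\cT\widetilde Y\le\bE\Psi(x)+\sqrt{2\log(3m)/m}+3p^2/m .
$$

Put $\delta=q'-q$. For $v\perp x$ write
$\tH_0(x+v)=\tH_0(x)+\<\nabla\tH_0(x),v\>+\rho(v)$. Since
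$\|\frac1m\sum v_i\|_2\le m^{-1/2}$, the linear terms contribute at most
$p^2/\sqrt m$ to $\bE\Psi(x)$. The remaining process
$Y_i(v):=\sqrt t\,\rho(v)+\sqrt{t'-t}\,\tH_i(x+v)$ has covariance
$\zeta(\<v,v'\>)/D$, where
$$
\zeta(r)=t\bigl(\xi(q+r)-\xi(q)-\xi'(q)r\bigr)+(t'-t)\xi(q+r).
$$
This polynomial has non-negative coefficients, so
$\zeta(\delta)-\zeta(r)\le\zeta'(\delta)(\delta-r)$ for $|r|\le\delta$. On the
sphere $\|v\|_2^2=\delta$ we thus have
$\bE(Y_i(v)-Y_i(v'))^2\le\zeta'(\delta)\|v-v'\|_2^2/D$. Comparison with a linear
process by $2^\circ$ gives $\bE\sup Y_i\le\sqrt{\delta\zeta'(\delta)}$. Finally,
$\zeta'(\delta)=t'\xi'(q')-t\xi'(q)$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{T-3.1}]
Fix $\delta\in(0,1)$. Choose $m$ with $\kappa_m\le\delta^2$, and take $K$ so
large that Lemma \ref{L-2.3} holds with $k=m+1$ and $\eps=\delta^2$. Let $z$ be
as in the definition of $E_{\rm free}$.

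Realize $g$ as $g(1)$, where $g(t)$ is a $d$-dimensional free Brownian motion
which is free from $W^*(u)*\cF$. Let $\cM_t$ be generated by $u$, $\cF$ and the
$g(r)$ with $r\le t$. Put
$$
z_t:=E_{\cM_t}(z),\qquad q(t):=\|z_t\|_2^2,\qquad e(t):=H(u,g(t),z_t).
$$
Then $\|z_t\|\le R$, $e(0)=0$ and $e(1)=H(u,g,z)$. The function $q$ is
non-decreasing. It is also continuous, since it is a polynomial in $t$ when $z$
is a polynomial in $u$, $\cF$ and $g(1)$, and the general case follows by
approximation. We claim that, for $t<t'$, $q=q(t)$ and $q'=q(t')$,
\begin{equation}\label{F-3.2}
e(t')-e(t)\le\sqrt{(q'-q)\bigl(t'\xi'(q')-t\xi'(q)\bigr)}+2\delta^2 .
\end{equation}

Adjoin to $\cM_t$ a family of $m$ free copies of the process
$(g(r)-g(t))_{t\le r\le t'}$. Let $x_1,\dots,x_m$ be the resulting copies of
$z_{t'}$, and put $x=z_t$. The $m$ copies of $\cM_{t'}$ are free with
amalgamation over $\cM_t$. Hence $(x,x_1,\dots,x_m)$ has exactly the Gram matrix
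prescribed in Lemma \ref{L-3.3}.

Let $g^1,\dots,g^m$ be the copies of $(g(t')-g(t))/\sqrt{t'-t}$. Put
$g^0=g(t)/\sqrt t$ if $t>0$, and let $g^0$ be an additional free semicircular
tuple if $t=0$. Then $(u,g^0,\dots,g^m)$ is part of a countable standard
semicircular system generating the whole algebra. Since $H$ is linear in $g$,
\begin{equation}\label{F-3.3}
e(t')-e(t)=\frac1m\sum_{i=1}^m\Bigl\{\sqrt t\,\bigl(H(u,g^0,x_i)-H(u,g^0,x)\bigr)
+\sqrt{t'-t}\,H(u,g^i,x_i)\Bigr\}.
\end{equation}

For $\eta>0$, let $\cT_\eta$ be the set of tuples in $(M_{N,R}^{sa})^{m+1}$ whose
Gram matrix is within $\eta$ of the prescribed one. Let $Y$ be the right-hand
side of \eqref{F-3.3} with a GUE tuple $(U,G^0,\dots,G^m)$ in place of
$(u,g^0,\dots,g^m)$, regarded as a process on $\cT_\eta$. By Lemma \ref{L-1.1},
$e(t')-e(t)\le\sup_{\cT_\eta}Y+\eta$ with high probability. Conditioning on a
good $U$ and using $1^\circ$ and Lemma \ref{L-2.3}, we obtain
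$$
e(t')-e(t)\le\limsup_{N\to\infty}\bE\sup_{\cT_\eta}\widetilde Y+\delta^2+\eta .
$$
By polar decomposition, every tuple in $\cT_\eta$ is within $O(\sqrt\eta)$ of a
tuple in the set $\cT$ of Lemma \ref{L-3.3}, uniformly in $N$. The Lipschitz
bound in \S\S1.4 allows us to let $\eta\to0$, and \eqref{F-3.2} follows.

Now choose $0=t_0<\dots<t_k=1$ with $k\le2/\delta$ such that $q_i:=q(t_i)$
satisfies $q_i-q_{i-1}\le\delta$. Put $y_i=t_i\xi'(q_i)$ and
$h=\sqrt{\xi''+\delta}$. By \eqref{F-3.2} and the arithmetic-geometric mean
inequality,
$$
H(u,g,z)\le\frac12\sum_{i=1}^kh(q_i)(q_i-q_{i-1})
+\frac12\sum_{i=1}^k\frac{y_i-y_{i-1}}{h(q_i)}+4\delta .
$$
Since $h$ is increasing, the first sum is at most $\int_0^1h+\delta h(1)$. Since
$y_0=0$, summation by parts shows that the second sum is a non-decreasing
function of each of $y_1,\dots,y_k$. Replacing $y_i$ by $\xi'(q_i)\ge y_i$ for
$i\ge1$, we bound it by $\int_0^1\xi''/h\le\int_0^1h$. Therefore
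$$
E_{\rm free}(p,K,R)\le\int_0^1\sqrt{\xi''(q)+\delta}\,dq+\delta h(1)+4\delta
$$
for all large $K$, and we let $\delta\to0$.
\end{proof}

\subsection{The lower bound}
Let $A(G,X)$ be the Hessian of $H(U,G,\cdot)$ at $X$, a symmetric operator on
$M_N^{sa}$. We need its spectrum at all points $X$ at once.

\begin{lemma}\label{L-3.4}
Let $R\ge1$ and $\eps>0$, and let $\phi$ be a bounded Lipschitz function on
$\bR$. For all sufficiently large $K$, with high probability every
$X\in M_{N,R}^{sa}$ satisfies
$$
\biggl|\frac1D\Tr\,\phi(A(G,X))
-\int\phi\Bigl(y\sqrt{\xi''(\|X\|_2^2)}\Bigr)\,d\gamma_{0,2}(y)\biggr|\le\eps .
$$
\end{lemma}

\begin{proof}
Fix a good $U$. Constants $C$ depend only on $p$ and $R$. For operators on
$M_N^{sa}$ put $\|B\|_\hs^2:=\frac1D\Tr B^*B$.

\emph{Step 1.} For every deterministic $G$ we have
\begin{equation}\label{F-3.4}
\begin{split}
\|A(G,X)\|_\hs&\le CK^{-1/2}\|G\|_2,\\
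\|A(G,X)-A(G,X')\|_\hs&\le CK^{-1/2}\|G\|_2\|X-X'\|.
\end{split}
\end{equation}
Indeed, write $H=\Re\sum_j\tr(Y_jw_j)$ with $\sum_j\|Y_j\|_2^2=\|G\|_2^2$. The
Hessian is a sum of $p(p-1)$ bilinear forms in $(v,v')$. Up to exchanging $v$ and
$v'$, each has the form
$$
K^{-(p-1)/2}\,\Re\sum_j\tr\bigl(c_jY_ja_j\,v\,U_{j_l}b_j\,v'\bigr)
$$
for some $l$, where $a_j,b_j,c_j$ are words in $X$ and $U$ which do not depend on
the index $j_l$. The $\hs$-norm of this form is at most the
$L^2(\tr\otimes\tr)$-norm of
$K^{-(p-1)/2}\sum_jc_jY_ja_j\otimes U_{j_l}b_j$. Sum over $j_l$ using the bound
on the Gram matrix of $U$, and then over the $K^{p-2}$ values of the other
indices by the Cauchy--Schwarz inequality. This proves the first bound, and
telescoping proves the second.

\emph{Step 2.} Fix $X$, put $q=\|X\|_2^2$ and $A=A(G,X)$, and let $f''$ be the
second derivative of $f(U,\cdot)$ at $X$. If $\Gamma$ is a GUE matrix, then
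$$
\<v,(\bE A^2)v'\>=\bE\<f''(v,\Gamma),f''(v',\Gamma)\>.
$$
Estimating each word separately, we see that $\bE A^2$ has norm at most $C$ both
for $\|\cdot\|_2$ and for the operator norm on $M_N^{sa}$.

Apply \eqref{F-2.2} to $Z=X+av+b\Gamma$ and $Z'=X+a'v'+b'\Gamma$, first with
$v,v',\Gamma$ normalized in operator norm, and take the coefficient of $aba'b'$.
It follows that
$$
\<f''(v,\Gamma),f''(v',\Gamma)\>
=\xi''(q)\<v,v'\>\|\Gamma\|_2^2+O\bigl(K^{-1/2}\|v\|\|v'\|\|\Gamma\|^2\bigr)+r,
$$
where $r$ is a sum of products of inner products, each containing a factor
$\<v,X\>$, $\<v,\Gamma\>$ or $\<\Gamma,X\>$. Put $B=\bE A^2-\xi''(q)I$, let $v$
be a GUE matrix independent of $\Gamma$, and take $v'=Bv$. These three factors
then tend to zero, while $\|v'\|\le C\|v\|$. Taking expectations gives, uniformly
in $X$,
$$
\|B\|_\hs^2=\bE\<v,Bv'\>\le CK^{-1/2}+o(1)\qquad(N\to\infty).
$$

The even moments of $A_{\rm free}$ are sums, over non-crossing pairings, of
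nested products of the map $\Sigma(M)=\bE[AMA]$ applied to $I$. This map is
completely positive and symmetric, so it has norm at most $\|\bE A^2\|\le C$ for
both the operator norm and the $\hs$-norm. By induction on the pairing, the
$2k$th moment is close to $\xi''(q)^k$ times the $k$th Catalan number when $K$,
and then $N$, are large.

In $4^\circ$ we have $\sigma\le C$, and $\nu\le CK^{-1/2}$ by \eqref{F-3.4}.
Hence the same conclusion holds for the expected even moments of $A$, while the
odd ones vanish. Thus $\bE\frac1D\Tr\,\phi(A)$ is within $\eps/3$ of the integral
in the statement, uniformly in $X$, for large $K$ and $N$.

\emph{Step 3.} By \eqref{F-3.4} and $1^\circ$, for fixed $X$ the quantity
$\frac1D\Tr\,\phi(A(G,X))$ deviates from its mean by more than $\eps/3$ with
probability at most $2e^{-cKD}$. Here $c>0$ does not depend on $K$ or $N$. With
high probability $\|G\|_2\le2\sqrt d$. By the second bound in \eqref{F-3.4}, it
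is then enough to consider an operator norm net in $M_{N,R}^{sa}$ whose mesh is a
small constant times $d^{-1/2}$. Such a net has $e^{O(D\log K)}$ points, so a
union bound completes the proof for large $K$.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{T-3.1}]
Fix $\eps\in(0,1)$ and $\delta>0$ with $1/\delta$ an integer. Choose a bounded
Lipschitz function $\psi\ge0$ which vanishes on $(-\infty,2-\eps]$ and satisfies
$\int\psi^2\,d\gamma_{0,2}=2$. Put
$$
\psi_k(y):=\psi\bigl(y/\sqrt{\xi''(k\delta)}\bigr),\qquad
R_1:=3\|\psi\|_\infty,\qquad R:=R_1/\sqrt\delta .
$$
Take $K$ so large that $E_{\rm free}(p,K,R)\le2$ and that Lemma \ref{L-3.4} holds
with error $1$ for each $\phi=\psi_k^2$, $1\le k<1/\delta$.

Let $s_1,s_2,\dots$ be free standard semicircular generators of $\cF$, and put
$\cN_k=W^*(u,g,s_1,\dots,s_k)$. We construct self-adjoint $x_k\in\cN_k$ with
$\|x_k\|_2^2=k\delta$ and $\|x_k\|\le k\sqrt\delta R_1$, starting from
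$x_1=\sqrt\delta s_1$. Write $H(x)$ for $H(u,g,x)$.

Given $x_k$, the Hessian of $H$ at $x_k$ is $v\mapsto A\#v$. Here $A$ is a
self-adjoint element of the algebraic tensor product $\cN_k\otimes\cN_k^{op}$,
the action is $(a\otimes b)\#v=avb$, and $A\#$ preserves self-adjointness. On
matrices, the normalized trace of $v\mapsto avb$ is $\tr\,a\,\tr\,b$. By Lemma
\ref{L-1.1}, the distribution of $A$ under $\tau\otimes\tau$ is therefore a limit
of spectral distributions of matrix Hessians. Lemma \ref{L-3.4} gives
$(\tau\otimes\tau)(\psi_k(A)^2)\ge1$.

The map $T\mapsto T\#s_{k+1}$ is isometric for $\|\cdot\|_2$ and satisfies
$\|T\#s_{k+1}\|\le3\|T\|$ \cite[Theorem 3.2.1]{BS}. So it extends to the
$C^*$-algebra generated by $A$. Let $v$ be $\psi_k(A)\#s_{k+1}$ divided by its
$\|\cdot\|_2$-norm. Then $v$ is self-adjoint and orthogonal to $\cN_k$, and
$$
\|v\|\le R_1,\qquad\<v,A\#v\>\ge(2-\eps)\sqrt{\xi''(k\delta)}.
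$$
Put $x_{k+1}=x_k+\sqrt\delta\,v$.

The polynomial $\theta\mapsto H(x_k+\theta v)$ has no linear term, because
$v\perp\cN_k$. It is bounded in absolute value by $2^{p+1}$ on $[-1,1]$, by the
bound $E_{\rm free}\le2$ applied to $(x_k+\theta v)/2$ and to $\pm g$. Its
coefficients are thus bounded by a constant depending only on $p$, so that
$$
H(x_{k+1})-H(x_k)\ge(1-\eps/2)\,\delta\sqrt{\xi''(k\delta)}-C_p\delta^{3/2}.
$$
Also $|H(x_1)|\le2\delta^{p/2}$. Summing over $k$, we find that
$H(x_{1/\delta})$ is at least $(1-\eps/2)E_\infty(p)$ up to an error which tends
to zero with $\delta$. Since $E_{\rm free}$ is non-decreasing in $R$, this and
the first assertion complete the proof.
\end{proof}

\section{The transportation costs}

We now separate the three costs defined in \S\S1.2.

\begin{thm}\label{T-4.1}
For every $L\ge1$ there are a quadratic potential $Q$ and a triangular polynomial
potential $V$ over $Q$ such that
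$$
L\,W_2<\liminf_{N\to\infty}W_{2,N},\qquad
L\limsup_{N\to\infty}W_{2,N}\le W_2^\map<\infty .
$$
\end{thm}

We produce the two gaps separately and then combine them.

\subsection{Transportation by maps}
The model is a spin glass with a planted solution. Talagrand's TCI shows that
planting is almost free of cost for matrices, whereas Theorem \ref{T-3.1}
prevents a free transport map from finding the solution.

\begin{prop}\label{P-4.2}
For every $\beta>4$ and $\eps\in(0,1]$ there are $Q$ and a triangular $V$ over
$Q$ such that
$$
\limsup_{N\to\infty}W_{2,N}\le\eps,\qquad\beta-3\le W_2^\map\le\beta .
$$
Moreover, there is $c>0$ such that the Brenier maps $T_N$ from $\lambda_N(Q)$ to
$\lambda_N(V)$ satisfy
$$
\liminf_{N\to\infty}\int\|T_N-P\|_2^2\,d\lambda_N(Q)\ge c
$$
for every tuple $P$ of self-adjoint non-commutative polynomials.
\end{prop}

\begin{proof}
Choose $p$ so large that
\begin{equation}\label{F-4.1}
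\beta^2|q|^p\le-\tfrac14\log(1-q^2)\qquad(|q|<1).
\end{equation}
This is automatic when $q^2\ge1-e^{-4\beta^2}$. For the other $q$ it is enough
that $\beta^2|q|^{p-2}\le\frac14$, which holds for large $p$. We take $K$ large,
in particular so large that $E_{\rm free}(p,K,3)\le2$, and we put
$$
C_1:=p\,4^p\sqrt d,\qquad a:=\beta C_1,\qquad b:=\eps/2 .
$$
For a standard semicircular system $(u,z_0,g)$, let
$$
S=(au,\,bz_0,\,g),\qquad\Theta(S)=\bigl(au,\,bz_0,\,g+\beta f(u,z_0)\bigr).
$$
This defines $Q$ and $V$. The words $w_j(u,z_0)$ are alternating products of
centered free elements, so $\|f(u,z_0)\|_2=1$. Hence $W_2^\map\le\beta$.

\emph{The matrix cost.} Let $(U,Z,G)$ be a GUE tuple and $\hat Z=Z/\|Z\|_2$. Put
$F=f(U,\hat Z)$ if $U$ is good and $\|\hat Z\|\le3$, and $F=0$ otherwise. Then
$\bE\|F-f(U,Z)\|_2^2\to0$.

Conditionally on $U$, let $\ell$ be the density of the law of $G+\beta F$ with
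respect to that of $G$. Let $F'$ be a conditionally independent copy of $F$, and
let $q$ be the inner product of the two corresponding uniform unit vectors. A
Gaussian integration, \eqref{F-2.2} and \eqref{F-4.1} give
$$
\bE\,\ell(G)^2=\bE\exp\bigl(\beta^2D\<F,F'\>\bigr)
\le\exp\bigl(C\beta^2K^{-1/2}D\bigr)\,\bE(1-q^2)^{-D/4},
$$
where $C$ depends only on $p$. The density of $q$ is proportional to
$(1-q^2)^{(D-3)/2}$. The last expectation is therefore the ratio of beta
functions $B(\frac12,\frac{D-2}4)/B(\frac12,\frac{D-1}2)$, which stays bounded as
$D\to\infty$.

The relative entropy is at most $\log\bE\,\ell(G)^2$. Talagrand's TCI \cite{T},
applied conditionally on $U$, thus couples $G+\beta F$ with a GUE tuple $G'$
independent of $U$ so that
$$
\bE\|G+\beta F-G'\|_2^2\le2C\beta^2K^{-1/2}+o(1).
$$
Let $Z'$ be a GUE matrix independent of everything else. Then $(aU,bZ',G')$ has
law $\lambda_N(Q)$, and $(aU,bZ,G+\beta f(U,Z))$ has law $\lambda_N(V)$. Hence
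$$
\limsup_{N\to\infty}W_{2,N}^2\le2b^2+2C\beta^2K^{-1/2}\le\eps^2
$$
for large $K$.

\emph{The cost of a map.} Let $X=(au',bz,y)$ have law $\tau_V$ in a tracial
algebra containing $\cN$, where $\cN$ is either $W^*(S)$ or $W^*(S)*\cF$. Put
$z^\circ=E_\cN(z)$. Then $\|z^\circ\|\le2$ and $\|z^\circ\|_2\le1$, so
$H(u,g,z^\circ)\le2$. The law of $X$ gives $\<y,f(u',z)\>=\beta$ and
$\|f(u',z)\|_2=1$. Telescoping each word and using $\|g\|_2=\sqrt d$, we get
$$
\beta\le\|y-g\|_2+C_1\|u'-u\|_2+C_1\|z-z^\circ\|_2+2 .
$$
If $\|X-S\|_2\le\beta$, then $C_1\|u'-u\|_2\le1$ by the choice of $a$. In every
case, therefore,
\begin{equation}\label{F-4.2}
\|X-S\|_2+C_1\|z-z^\circ\|_2\ge\beta-3 .
\end{equation}
When $X$ lies in $\cN$ we have $z=z^\circ$, and so $W_2^\map\ge\beta-3$.

\emph{The Brenier maps.} Fix $P$, and pass to a subsequence along which the lower
limit in the statement is attained. Both ensembles have bounded operator norms
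with high probability. Along a further subsequence, the expected moments of the
optimal couplings converge to those of a pair $(S,X)$ with marginals $\tau_Q$ and
$\tau_V$. This pair satisfies $\|X-S\|_2\le1$, and $\|X-P(S)\|_2^2$ equals the
lower limit. By \eqref{F-4.2} with $\cN=W^*(S)$,
$$
\|X-P(S)\|_2\ge b\|z-z^\circ\|_2\ge b(\beta-4)/C_1 . \qedhere
$$
\end{proof}

By \eqref{F-0.1} and \eqref{F-4.2}, no coupling of $\tau_Q$ and $\tau_V$ which is
optimal for $W_2$ is given by a map out of $S$ in this example.

\subsection{Transportation by couplings}
The other gap is simpler. It comes from a hidden variable which a semicircular
system can accommodate but GUE matrices cannot, much as a regular tree is
bipartite while a random regular graph is not.

\begin{prop}\label{P-4.3}
Let $k$ be large and $\theta=k^{-1/4}$. Let $\tau_Q$ be the law of a standard
semicircular system $(z,x_1,\dots,x_k,y_1,\dots,y_k)$, and let $\Theta$ replace
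each $y_i$ by $y_i+\theta zx_iz$. Then, with a universal constant $C$,
$$
W_2\le\sqrt6,\qquad
\frac{k^{1/4}}{54}-C\le\liminf_{N\to\infty}W_{2,N}
\le\limsup_{N\to\infty}W_{2,N}\le k^{1/4}.
$$
\end{prop}

\begin{proof}
Since $4\theta<1$, the power series $T=(1-\theta^2z^2\otimes z^2)^{1/2}$
converges absolutely. Put $\tilde y_i=T\#y_i+\theta zx_iz$. Then $(x,\tilde y)$
is a $W^*(z)$-valued semicircular system \cite{Sh}. Its covariances, for
$a\in W^*(z)$, are
\begin{gather*}
E(x_iax_j)=E(\tilde y_ia\tilde y_j)=\delta_{ij}\tau(a),\\
E(x_ia\tilde y_j)=E(\tilde y_iax_j)=\delta_{ij}\theta\,\tau(az)z .
\end{gather*}
On scalars $a$, these agree with the covariances of a standard system.
Evaluating each non-crossing pairing from the inside out, we see that
$(x,\tilde y)$ is a standard semicircular system. Adjoin a standard semicircular
$z'$ free from everything, and couple $\Theta(z,x,y)$ with $(z',x,\tilde y)$.
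This gives
$$
W_2^2\le2+k\|T-1\|_2^2\le2+k\theta^4\tau(z^4)^2=6 .
$$

The map $\Theta$ gives the upper bound on $W_{2,N}$. For the lower bound put
$h(Z,X,Y)=\sum_i\tr(Y_iZX_iZ)$. Take any coupling of
$(Z,X,Y)\sim\lambda_N(V)$ with a GUE tuple $(Z',X',Y')$, and let $\Delta$ be the
$\|\cdot\|_2$-distance between the two tuples. Then $h(Z,X,Y)\to k\theta$ in
probability.

Put $U_i^\pm=(X_i'\pm Y_i')/\sqrt2$. We have
$$
2h(Z,X',Y')=\sum_i\tr(ZU_i^+ZU_i^+)-\sum_i\tr(ZU_i^-ZU_i^-).
$$
With high probability both $U^+$ and $U^-$ are good, and $Z,X_i,Y_i'$ have norm
at most $3$. In that case \eqref{F-2.1} gives $h(Z,X',Y')\le9c_0\sqrt k$, and the
Cauchy--Schwarz inequality gives $h(Z,X,Y)-h(Z,X',Y')\le54\sqrt k\,\Delta$. Hence
$\Delta\ge(k\theta-1-9c_0\sqrt k)/(54\sqrt k)$ with high probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-4.1}]
Choose $k$ in Proposition \ref{P-4.3} so that $\liminf W_{2,N}\ge3L$. Then apply
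Proposition \ref{P-4.2} with $\eps=1$ and $\beta=4+L(k^{1/4}+1)$. Add the two
potentials in disjoint sets of variables.

Free products of couplings and \eqref{F-0.1} give $W_2\le\sqrt7<3$. Products and
marginals of classical couplings give
$$
3L\le\liminf_{N\to\infty}W_{2,N}\le\limsup_{N\to\infty}W_{2,N}\le k^{1/4}+1 .
$$
Finally, the semicircular variables of Proposition \ref{P-4.3} can be regarded as
part of the free noise $\cF$ in Proposition \ref{P-4.2}. So
$W_2^\map\ge\beta-3$, and $W_2^\map$ is finite because of the map $\Theta$.
\end{proof}

The unequal variances in $Q$ are needed only to make the ratios large. Replacing
$(S_i,X_i)$ by $(S_i/a_i,a_iX_i)$ preserves $\<S,X\>$, so it shifts the three
squared costs by the same constant in the limit. Hence the strict inequalities
$$
W_2<\liminf_{N\to\infty}W_{2,N}\le\limsup_{N\to\infty}W_{2,N}<W_2^\map
$$
also occur for a polynomial multi-matrix model when the reference distribution is
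the standard semicircular one.

\end{document}
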